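# A Hopf–Rinow theorem for the manifold of all Riemannian metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bauer, Harms and Michor asked whether the space of Riemannian metrics on a closed manifold carries a geodesically complete metric. We construct explicit diffeomorphism-invariant examples in every dimension $n\ge2$ and of every integer Sobolev order $k>n/2$. The metric completion is exactly the space of $H^k$ Riemannian metrics. Any two smooth metrics, and any two isometry classes, are joined by a smooth minimizing geodesic. The same results hold for immersions into any complete Riemannian manifold. We also show that no local metric has such a completion. Finally, we construct an invariant metric for which the unmodified Ricci flow is exactly a gradient flow.

## 1. Introduction

Let $M$ be a closed connected manifold of dimension $n\ge2$, and let $\operatorname{Met}(M)$ be its space of smooth Riemannian metrics. Bauer, Harms and Michor [BHM] studied $\operatorname{Diff}(M)$-invariant metrics of the form
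$$G_g(h,h)=\int_M\langle P_gh,h\rangle_g\,d\mu_g, \tag{1}$$
where $P_g$ is a positive, symmetric, bijective pseudodifferential operator depending smoothly on $g$. They left two problems open.

1. Is there a geodesically complete metric [BHM, §4.5]?
2. Is the Ricci vector field a gradient for some metric (1)? They give a criterion in [BHM, §5], but no example defined on all of $\operatorname{Met}(M)$.

We answer both questions affirmatively.

### Previous results

**Metrics.** The completion of Ebin's $L^2$ metric [Eb] contains degenerate, merely measurable tensors (Clarke [Cl]). Its metric quotient by diffeomorphisms is a ray (Mio [Mi]). Volume weights remove part of the degeneracy of the completion (Clarke–Rubinstein [CR]). For Sobolev metrics, the geodesic equation is known to be locally well posed [BHM, BBHM]. The construction of a metric whose completion contains no degenerate metrics is stated as a goal in [BBHM]. Maier [Ma] makes any strong metric on a separable Hilbert manifold complete, with minimizing geodesics, by a conformal change. That construction is not invariant and does not address smooth metrics.

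**Maps.** Completeness and the existence of minimizing geodesics in the Sobolev completion are known for curves [BMM, Br1], for diffeomorphism groups [BV], and for surfaces in Euclidean space (Bauer–Maor–Wirth [BMW]). Following Mumford, [BMW] conjecture such results for all dimensions and for curved targets.

**Regularity.** For curves and diffeomorphisms, Bruveris [Br2] proved that a geodesic with smooth *non-conjugate* endpoints is smooth. Heslin [He] proved two-point regularity for weak metrics on diffeomorphism groups, where the geodesic is assumed more regular than finite energy requires.

**Ricci flow.** Perelman [Pe] showed that Ricci flow is a gradient flow modulo diffeomorphisms; see [KL, §10].

### New results

Put $\sigma=\frac n2+\frac14$ and $p=2n+3$. Let $\varphi_i$ be an orthonormal eigenbasis of the scalar Laplacian $\Delta_g\ge0$, with eigenvalues $\lambda_i$. Define the local zeta function and the weight
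$$\zeta_g(x)=\sum_i(1+\lambda_i)^{-\sigma}\varphi_i(x)^2,\qquad \Phi(g)=1+\int_M\zeta_g^{\,p}\,d\mu_g .$$
Write $\|T\|_{k,g}^2=\sum_{j=0}^k\int_M|\nabla^jT|_g^2\,d\mu_g$.

Fix an integer $k>n/2$. Let $(Q,G)$ be either of the following.

* **Metrics.** $Q=\operatorname{Met}^k(M)$ is the space of Riemannian metrics of class $H^k$, and
$$G_g(h,h)=\Phi(g)\,\|h\|_{k,g}^2 .$$
This is (1) with $P_g=\Phi(g)\sum_{j\le k}(\nabla^j)^*\nabla^j$.

* **Immersions.** $Q=\operatorname{Imm}^{k+1}(M,N)$ is the space of $H^{k+1}$ immersions into a complete Riemannian manifold $(N,g_N)$, and
$$G_q(h,h)=\Phi(g)\,\|h\|_{k+1,g}^2,\qquad g=q^*g_N .$$
Here $\nabla$ is the Levi-Civita connection of $g$ coupled with the connection of $q^*TN$.

Let $Q^\infty$ be the set of smooth elements of $Q$. The group $\mathcal D=\operatorname{Diff}^{k+1}(M)$ acts on $Q$ by pullback.

**Theorem A.**

(a) *$G$ is a smooth, strong, $\mathcal D$-invariant Riemannian metric on $Q$.*

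(b) *$Q$ is metrically and geodesically complete. Any two points in the same component are joined by a minimizing geodesic.*

(c) *A geodesic with smooth initial position and velocity is smooth on $\mathbb R\times M$.*

(d) *Every geodesic segment with smooth endpoints is smooth, whether or not the endpoints are conjugate.*

(e) *The infimum $\inf_{\phi\in\mathcal D}\operatorname{dist}(q_0,\phi^*q_1)$ is attained whenever it is finite. It makes each component of $Q/\mathcal D$ a complete geodesic metric space. If $q_0$ and $q_1$ are smooth, every optimal $\phi$ is smooth.*

In particular, $\operatorname{Met}(M)$ is geodesically complete, and any two of its points are joined by a minimizing geodesic of smooth metrics. Its distance is therefore the restriction of the distance of $Q$, and its completion is $\operatorname{Met}^k(M)$. The range $k>n/2$ is exactly the range in which $H^k$ tensors are continuous.

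For immersions, Theorem A gives the completeness properties sought in [BMW], at all integer orders in their range. Our weight is spectral, whereas their conjecture proposes mean-curvature weights. We do not treat fractional orders.

**Corollary B.** *For the right-invariant $H^{k+1}$ metric on $\operatorname{Diff}(M)$, any two isotopic smooth diffeomorphisms are joined by a smooth minimizing geodesic. The same holds for regularly homotopic smooth closed curves in Euclidean space, with the metric $\sum_{j=0}^m\int|\partial_s^jh|^2ds$, $m\ge2$.*

The weight $\Phi$ is nonlocal, and this is unavoidable. Call a metric on $\operatorname{Met}(M)$ *local up to volume* if
$$G_g(h,h)=\int_M\mathcal Q(\operatorname{Vol}(g),g,h)\,d\mu_g,$$
where $\mathcal Q(V,g,h)(x)$ is continuous in $(V,x)\in(0,\infty)\times M$, depends only on $V$ and the isometry class of the germ of $(g,h)$ at $x$, and vanishes when the germ of $h$ does. This covers all integer-order Sobolev metrics with curvature and volume weights, including those of [BHM, §4].

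**Theorem C.** *If $G$ is local up to volume, there is a path of finite $G$-length in $\operatorname{Met}(M)$ along which the diameter tends to infinity.*

The second problem is solved by a different metric.

**Theorem D.** *There is a $\operatorname{Diff}(M)$-invariant metric of the form (1) on all of $\operatorname{Met}(M)$, with $P_g$ of order zero, for which $\operatorname{grad}\lambda=-\operatorname{Ric}$. Here $\lambda$ is Perelman's functional. Thus Ricci flow is exactly $\partial_tg=2\operatorname{grad}\lambda$.*

### Conventions and standard facts

Fix a smooth background metric $\hat g$, with connection $D$ and measure $\hat\mu$. It defines the norms $\|\cdot\|_{H^j}$. We use the Gagliardo–Nirenberg inequality
$$\|D^jS\|_{L^{2k/j}}\le C\|S\|_{L^\infty}^{1-j/k}\|S\|_{H^k}^{j/k},\qquad 0\le j\le k. \tag{2}$$

A Riemannian metric on a Hilbert manifold is *strong* if it induces the Hilbert topology on each tangent space. For smooth strong metrics the following facts hold [La, VII–VIII]:

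* the geodesic spray is smooth, and the distance induces the manifold topology;
* short geodesics minimize length, and energy minimizers are geodesics;
* metric completeness implies geodesic completeness.

The group $\mathcal D$ is a Hilbert manifold and a topological group. Its right translations are smooth, and smooth diffeomorphisms are dense in it. It acts continuously, by bounded linear maps, on $H^k$ tensors and on $H^{k+1}$ functions [Eb, IKT].

## 2. A Sobolev inequality with a universal constant

**Lemma 2.1.** *$\Phi$ is diffeomorphism invariant and extends to a smooth function on $\operatorname{Met}^s(M)$ for every $s\ge\sigma$.*

*Proof.* Invariance is clear. We use the perturbation theorem of [BBHM], the second theorem of its introduction. It states that if $s>\max(n/2,1)$ and $r,r-2\tau\in[-s,s]$, then
$$\operatorname{Met}^s(M)\ni g\longmapsto(1+\Delta_g)^\tau\in L(H^r,H^{r-2\tau})$$
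is real analytic. Take $r=\tau=-\sigma$.

Let $\delta_x$ be the Dirac distribution relative to $\hat\mu$. Since $\sigma>n/2$, the map $x\mapsto\delta_x\in H^{-\sigma}$ is continuous. Hence $B\mapsto\big(x\mapsto(B\delta_x)(x)\big)$ is a bounded linear map $L(H^{-\sigma},H^\sigma)\to C^0(M)$. For smooth $g$, expansion in eigenfunctions gives
$$\big((1+\Delta_g)^{-\sigma}\delta_x\big)(x)=\frac{d\mu_g}{d\hat\mu}(x)\,\zeta_g(x).$$
So $g\mapsto\zeta_g\in C^0(M)$ extends smoothly, and therefore so does $\Phi$. ∎

**Proposition 2.2.** *There is a constant $C=C(n,k)$ such that, for every smooth metric $g$ and every smooth section $T$ of a Euclidean vector bundle with a metric connection,*
$$\sup_M|T|\le C\,\Phi(g)^{1/2}\|T\|_{k,g}. \tag{3}$$

*Proof.* In this proof, $\|\cdot\|_r$ is the $L^r$ norm for the measure $m=\Phi(g)\mu_g$, and pointwise norms are taken with $g$. Put
$$\nu=\frac{2\sigma p}{p-1}=n+1-\frac1{4(n+1)}<2k .$$

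*Step 1: a Faber–Krahn inequality.* Let $y$ be a Lipschitz function with $\int y^2d\mu_g=1$. Set $A=\{y\ne0\}$ and $c_i=\int y\varphi_i\,d\mu_g$. Then $\sum c_i^2=1$, and $c_i^2\le\int_A\varphi_i^2d\mu_g$ by Cauchy–Schwarz. Jensen's and Hölder's inequalities give
$$\Big(\int(y^2+|dy|^2)\,d\mu_g\Big)^{-\sigma}\le\sum_ic_i^2(1+\lambda_i)^{-\sigma}\le\int_A\zeta_g\,d\mu_g\le m(A)^{1-1/p}.$$
The last step uses $\int\zeta_g^p\,d\mu_g\le\Phi^{p-1}$. By homogeneity, every Lipschitz $y$ satisfies
$$\|y\|_2\le m\{y\neq0\}^{1/\nu}(\|y\|_2+\|dy\|_2).$$
Apply this to $|y|^{r/2}$ and use Hölder's inequality. For $2\le r<\infty$ we obtain
$$\|y\|_r\le\tfrac r2\,m\{y\ne0\}^{1/\nu}(\|y\|_r+\|dy\|_r). \tag{4}$$

*Step 2: first-order inequalities.* We claim that
$$\|y\|_{\bar r}\le C(r,\bar r,\nu)(\|y\|_r+\|dy\|_r)\quad\text{if }2\le r<\bar r\le\infty,\quad \tfrac1r-\tfrac1{\bar r}<\tfrac1\nu . \tag{5}$$
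This follows by the truncation method of De Giorgi and Stampacchia; compare [BCLS].

Assume $y\ge0$ and $\|y\|_r+\|dy\|_r=1$. Let $V(t)=m\{y>t\}$, so that $V(1)\le1$. Applying (4) to $(y-t)_+$ gives
$$V(t')\le C(t'-t)^{-r}V(t)^{r/\nu},\qquad 1\le t<t'.$$

If $\bar r=\infty$, then $\kappa=r/\nu>1$. Put $t_j=1+L(1-2^{-j})$, where $L^r=C2^{r\kappa/(\kappa-1)}$. Induction gives $V(t_j)\le2^{-jr/(\kappa-1)}$. Hence $y\le1+L$.

If $\bar r<\infty$, choose a finite $\rho>\bar r$ with $\kappa:=1-r/\rho\le r/\nu$. For $t\ge1$ we then have $V(2t)\le Ct^{-r}V(t)^\kappa$. The numbers $z_j=2^{j\rho}V(2^j)$ satisfy $z_0\le1$ and $z_{j+1}\le C2^\rho z_j^\kappa$. Since $\kappa<1$, they are uniformly bounded. Thus $V(t)\le Ct^{-\rho}$ for $t\ge1$. Together with $\|y\|_r\le1$, this bounds $\|y\|_{\bar r}$ and proves (5).

*Step 3: iteration.* Let $r_j=2k/j$, so that $r_0=\infty$ and $r_k=2$. Successive reciprocals differ by $1/(2k)<1/\nu$. By (5) and Kato's inequality $|d|S||\le|\nabla S|$,
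$$\|S\|_{r_{j-1}}\le C(\|S\|_{r_j}+\|\nabla S\|_{r_j}).$$
Iterating gives $\|T\|_\infty\le C\sum_{j\le k}\|\nabla^jT\|_2$, which is (3). ∎

## 3. The structure of $G$

We treat both cases on an open subset $U\supset Q$ of a Hilbert space $H$. To $q\in U$ and $h\in H$ we associate a metric $g=g(q)$ and sections $u$, $w$, $T$.

**Metrics.** Put $H=H^k(S^2T^*M)$, $U=Q$, $g=u=q$ and $w=T=h$.

**Immersions.** By Nash's theorem, assume that $N\subset\mathbb R^l$ isometrically. Let $\pi:W\to N$ be a smooth retraction of an open neighbourhood of $N$. Put $H=H^{k+1}(M,\mathbb R^l)$ and
$$U=\{q\in H: q(M)\subset W,\ \pi\circ q\text{ is an immersion}\},\qquad g(q)=(\pi\circ q)^*g_N.$$
Write $h'=d\pi(q)h$ and $h''=h-h'$. Extend $G$ to $U$ by
$$G_q(h,h)=\Phi(g)\big(\|h'\|_{k+1,g}^2+\|h''\|_{k+1,g}^2\big),$$
using the connection of $(\pi\circ q)^*TN$ on $h'$ and the trivial connection on $h''$. Put
$$u=(q,dq),\qquad w=(h,dh),\qquad T=(h',\nabla h',h'',dh'').$$

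In both cases, write $\|h\|_q^2=G_q(h,h)$. Then
$$\Phi(g)\|T\|_{k,g}^2\le2\|h\|_q^2. \tag{6}$$
The sections $u$ and $w$ belong to fixed vector bundles and are linear in $q$ and $h$ respectively. Their $H^k$ norms are equivalent to $\|q\|_H$ and $\|h\|_H$. The condition $q\in U$ says that $u$ takes values in a fixed open subset $\Omega$ of the total space of its bundle.

Let $F(u)$ denote any smooth tensor-valued function on $\Omega$, evaluated along $u$, and let $*$ denote a contraction. Then
$$g=F(u),\qquad T=F(u)*w,\qquad w=F(u)*T.$$
By the Christoffel and Gauss formulas, all our connections have the form
$$\nabla S=DS+F(u)*S+F(u)*Du*S.$$

A *monomial in $S$* is an expression
$$F(u)*D^{\alpha_1}u*\dots*D^{\alpha_r}u*D^\beta S,\qquad r\ge0,\quad\alpha_i\ge1,\quad\sum\alpha_i+\beta\le k. \tag{7}$$
Induction on $j\le k$ shows the following:

* $D^j(F(u)*S)$ is a sum of monomials in $S$;
* $\nabla^jS-D^jS$ is a sum of monomials in $S$ with $\beta<j$;
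* $\nabla^jT$ is a sum of monomials in $w$.

Choose $s$ with
$$\max\Big(\sigma,\ k-1+\frac n{2k}\Big)<s<k.$$
Then $H^s\subset C^0$, and $H^s\subset W^{\alpha,2k/\alpha}$ for $1\le\alpha\le k-1$. Let $X=H^s$ for metrics and $X=H^{s+1}$ for immersions. The inclusion $H\subset X$ is compact. Let $O\subset X$ be the open set defined by $u(M)\subset\Omega$, so that $U=O\cap H$.

**Lemma 3.1.** *There is a Hilbert space $Y$ such that*
$$\|h\|_q=\|A(q)h\|_Y,\qquad A(q)h=a(q)h+b(q)[h,q]. \tag{8}$$
*Here $a$ is a smooth map from $O$ to $L(H,Y)$, and $b$ is a smooth map from $O$ to the bounded bilinear maps $X\times H\to Y$. Smoothness refers to the topology of $X$.*

*Proof.* Convert the fibre metrics and the measure to the background ones by taking positive square roots. This introduces only factors $F(u)$. Thus $\|h\|_q$ is the background $L^2$ norm of a section $A(q)h$ whose components are $\Phi(g)^{1/2}$ times sums of monomials in $w$. Let $Y$ be this $L^2$ space.

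The factor $\Phi(g(q))^{1/2}$ is smooth on $O$ by Lemma 2.1, and so is $q\mapsto F(u)\in C^0$.

Suppose that all $\alpha_i\le k-1$ in a monomial. The maps $q\mapsto D^{\alpha_i}u\in L^{2k/\alpha_i}$ are bounded on $X$, and $h\mapsto D^\beta w\in L^{2k/\beta}$ is bounded on $H$. By Hölder's inequality, the monomial defines a smooth map $O\to L(H,Y)$. These terms form $a$.

The remaining monomials have the form $F(u)*D^ku*w$. They form $b$, because $\|D^ku\|_{L^2}\le C\|q\|_H$ and $\|w\|_{L^\infty}\le C\|h\|_X$. ∎

**Lemma 3.2.** *If $u$ takes values in a compact set $K\subset\Omega$, then*
$$\|h\|_H\le C_K(1+\|q\|_H)\,\|h\|_q. \tag{9}$$

*Proof.* Put $R=1+\|u\|_{H^k}$. By (2) and Hölder's inequality, the $L^2$ norm of (7) is at most
$$C_K\big(R\|S\|_{L^\infty}\big)^{1-\beta/k}\|S\|_{H^k}^{\beta/k}.$$
Apply this to $\nabla^jS-D^jS$, where $\beta<k$. Young's inequality lets us absorb $\|S\|_{H^k}$, giving
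$$\|S\|_{H^k}\le C_K\big(\|S\|_{k,g}+R\|S\|_{L^\infty}\big). \tag{10}$$
This holds for tensors $S$ of any fixed type. The same monomial estimate, applied to $w=F(u)*T$, gives
$$\|w\|_{H^k}\le C_K(\|T\|_{H^k}+R\|T\|_{L^\infty}).$$
By (3) and (6),
$$\sup_M|T|_g\le C(n,k)\|h\|_q. \tag{11}$$
This holds first for smooth $(q,h)$, and then for all $(q,h)\in U\times H$ by density. Combining these estimates with (6) and $\Phi\ge1$ proves (9). ∎

**Proof of Theorem A(a).** Lemma 3.1 shows that $G$ is smooth on $U$, and Lemma 3.2 shows that it is strong. Invariance holds for smooth data by construction, and in general by density. These properties pass to the submanifold $Q$. ∎

For immersions, the retraction $U\to Q$, $q\mapsto\pi\circ q$, does not increase the norm of tangent vectors. A path that minimizes in $Q$ therefore also minimizes in $U$. Hence **geodesics of $Q$ are geodesics of $U$**.

## 4. Completeness and minimizing geodesics

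We follow the scheme of [Br1, BMW]: estimates on metric balls, then the direct method. Let $I=[0,1]$, $\mathcal H=H^1(I,H)$ and $E(\gamma)=\frac12\int_I\|\dot\gamma\|_\gamma^2\,dt$.

**Lemma 4.1.** *Every metric ball $\mathcal B\subset Q$ is bounded in $H$, and weak limits of sequences in $\mathcal B$ lie in $Q$. On $\mathcal B$, the metrics $g(q)$ are uniformly equivalent to $\hat g$, and $\|h\|_H\le C\|h\|_q$.*

*Proof.* Let $\gamma$ be a path in $Q$ of length at most $L$, starting at the centre of the ball. Put $g_t=g(\gamma(t))$. For metrics, $\dot g=\dot\gamma$. For immersions, $\dot g=2\operatorname{Sym}\langle\nabla\dot\gamma,d\gamma\rangle$. In both cases (11) gives $|\dot g|_g\le C\|\dot\gamma\|_\gamma$. Integrating $\partial_t\log g_t(\xi,\xi)$ for each nonzero $\xi\in TM$ yields
$$e^{-CL}g_0\le g_t\le e^{CL}g_0.$$
For immersions, (11) also bounds $\sup_M|\dot\gamma|$ by $C\|\dot\gamma\|_\gamma$. Since $N$ is complete, all the images $\gamma(t)(M)$ lie in a fixed compact subset of $N$.

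Thus $u$ stays in a compact set $K\subset\Omega$ depending only on the ball. By (9),
$$\|\dot\gamma\|_H\le C_K(1+\|\gamma\|_H)\|\dot\gamma\|_\gamma .$$
Gronwall's inequality gives $1+\|\gamma(t)\|_H\le(1+\|\gamma(0)\|_H)e^{C_KL}$. Now (9) gives the comparison of norms.

Finally, weak convergence in $H$ implies uniform convergence of $u$. A weak limit therefore satisfies $u(M)\subset K$ and, for immersions, still takes values in $N$. ∎

Weak convergence in $\mathcal H$ implies weak convergence in $H$ at each time. By Arzelà–Ascoli, it also implies strong convergence in $C(I,X)$.

The next lemma controls the top-order term in (8). In that term, one factor is compact in space and the other is compact in time.

**Lemma 4.2.** *Let $B(t):X\times H\to Y$ be a norm-continuous family of bounded bilinear maps. If $y_i\rightharpoonup y$ and $z_i\rightharpoonup z$ in $\mathcal H$, then $B[\dot y_i,z_i]\rightharpoonup B[\dot y,z]$ in $L^2(I,Y)$.*

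*Proof.* Since $H\subset X$ is compact, there are finite-rank orthogonal projections $\Pi$ of $H$ with $\|1-\Pi\|_{L(H,X)}$ arbitrarily small. The $z_i$ are bounded in $C(I,H)$. So replacing $\dot y_i$ and $\dot y$ by their projections causes a uniformly small error in $L^2(I,Y)$.

By linearity, it remains to treat $\dot y_i=c_i(t)x$, where $x\in H$ is fixed and $c_i\rightharpoonup c$ in $L^2(I)$. Let $\omega\in L^2(I,Y)$. The functions $\langle B(t)[x,z_i(t)],\omega(t)\rangle$ converge pointwise to $\langle B(t)[x,z(t)],\omega(t)\rangle$ and are dominated by $C\|\omega(t)\|_Y$. They therefore converge strongly in $L^2(I)$. Pairing them with $c_i$ gives the required limit. ∎

**Proof of Theorem A(b).** A Cauchy sequence eventually lies in one ball, together with almost minimizing paths between its terms. By Lemma 4.1 it is Cauchy in $H$, and its limit lies in $Q$. Hence $Q$ is metrically complete, and so geodesically complete.

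Let $\gamma_i$ be an energy-minimizing sequence of paths in $Q$ with given endpoints. By Lemma 4.1 it is bounded in $\mathcal H$, and a subsequence converges weakly to a path $\gamma$ in $Q$ with the same endpoints.

Since $\gamma_i\to\gamma$ in $C(I,X)$, we have $a(\gamma_i)\to a(\gamma)$ and $b(\gamma_i)\to b(\gamma)$ uniformly in operator norm. Formula (8) and Lemma 4.2 give
$$A(\gamma_i)\dot\gamma_i\rightharpoonup A(\gamma)\dot\gamma\quad\text{in }L^2(I,Y).$$
Therefore $E(\gamma)\le\liminf E(\gamma_i)$, and $\gamma$ is a minimizing geodesic. ∎

## 5. Smoothness of geodesics

We work in $U$. Throughout, $\psi_\epsilon$ denotes the flow of an arbitrary smooth vector field $V$ on $M$.

### The initial value problem

**Lemma 5.1.** *Let $v\in H$. If $\epsilon\mapsto\psi_\epsilon^*v\in H$ is smooth near $0$ for every $V$, then $v$ is smooth.*

*Proof.* Differentiating at $0$ gives $\mathcal L_V^jv\in H$ for all $j$. Choose finitely many vector fields $V_i$ that span every tangent space. The operator $\sum_i\mathcal L_{V_i}^{2j}$ is elliptic of order $2j$. Elliptic regularity, applied for every $j$, proves the claim. ∎

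**Proof of Theorem A(c).** We use the equivariance argument of Ebin and Marsden [EM]; see also [Br2]. Let $\gamma(t)=\exp_q(tv)$, with $q$ and $v$ smooth. By invariance,
$$\psi_\epsilon^*\gamma(t)=\exp_{\psi_\epsilon^*q}(t\,\psi_\epsilon^*v).$$
The right side is a smooth $H$-valued function of $(t,\epsilon)$. Thus every $\mathcal L_V^j\gamma(t)$ is a smooth curve in $H$. The elliptic estimates for the operators in Lemma 5.1 show that $\gamma$ is a smooth curve in every Sobolev space. It exists for all time by (b). ∎

### A Fredholm property

Fredholm properties of exponential maps on diffeomorphism groups are studied in [MP]. We need one along geodesics that have no regularity beyond $H$.

For the geodesic $\gamma:I\to U$ with initial data $(q,v)$, define the endpoint and the final momentum by
$$e(q,v)=\gamma(1)\in H,\qquad\theta(q,v)=G_{\gamma(1)}(\dot\gamma(1),\cdot)\in H^*.$$
Both are smooth on their open domain. Write $e_v$ and $\theta_v$ for their partial derivatives in $v$ at a fixed point $(q,v)$.

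**Proposition 5.2.** *If $\eta_i\rightharpoonup0$ in $H$ and $\langle\theta_v\eta_i,e_v\eta_i\rangle\to0$, then $\eta_i\to0$ in $H$.*

*Proof.* Let $J_i$ be the derivative of $\gamma$ with respect to $v$ in the direction $\eta_i$. Then $J_i(0)=0$ and $\dot J_i(0)=\eta_i$. Since $J_i$ depends boundedly and linearly on $\eta_i$, we have $J_i\rightharpoonup0$ in $\mathcal H$. Hence $J_i\to0$ in $C(I,X)$.

For $z\in\mathcal H$ with $z(0)=0$, the first variation formula reads $E'(\gamma)z=\langle\theta(q,v),z(1)\rangle$. Differentiate in $v$ and then set $z=J_i$. This gives
$$E''(\gamma)[J_i,J_i]=\langle\theta_v\eta_i,e_v\eta_i\rangle\to0 .$$

Write $E=\frac12\|\mathcal F\|^2$, where $\mathcal F(\gamma)=A(\gamma)\dot\gamma\in L^2(I,Y)$. Then
$$E''[J_i,J_i]=\|\mathcal F'J_i\|^2+\langle\mathcal F,\mathcal F''[J_i,J_i]\rangle. \tag{12}$$
Now differentiate (8). Every term in which $a$ or $b$ is differentiated has norm at most $C\|J_i\|_{C(I,X)}$, and so tends to zero. With errors tending to zero in $L^2(I,Y)$, we obtain
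$$\mathcal F'J_i=A(\gamma)\dot J_i+b(\gamma)[\dot\gamma,J_i]+o(1),$$
$$\mathcal F''[J_i,J_i]=2b(\gamma)[\dot J_i,J_i]+o(1).$$
The second expression tends weakly to zero by Lemma 4.2. So (12) gives $\mathcal F'J_i\to0$.

The operators $A(\gamma(t))$ are uniformly bounded below by (9). Hence
$$\|\dot J_i(t)\|_H\le C\|J_i(t)\|_H+\varepsilon_i(t),\qquad\varepsilon_i\to0\text{ in }L^2(I).$$
Since $J_i(0)=0$, Gronwall's inequality gives $J_i\to0$ in $\mathcal H$.

Finally, the $J_i$ solve the linearized geodesic equation, a linear second-order ODE in $H$ with bounded coefficients. Solving it backwards gives
$$\|\eta_i\|_H\le C(\|J_i(t)\|_H+\|\dot J_i(t)\|_H)\quad\text{for all }t\in I.$$
Integrating in $t$ proves that $\eta_i\to0$. ∎

### The boundary value problem

Say that a bounded operator $L$ between Hilbert spaces has *property (F)* if $x_i\rightharpoonup0$ and $Lx_i\to0$ together imply $x_i\to0$.

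**Lemma 5.3.** *Let $\Theta$ be a smooth map between open subsets of Hilbert spaces, and suppose that $\Theta'(z)$ has property (F). Let $\Lambda$ be a family of smooth real functions whose differentials at $z$ separate the points of $\ker\Theta'(z)$. Let $z_\epsilon$ be a continuous curve with $z_0=z$. If $\Theta(z_\epsilon)$ and all $\ell(z_\epsilon)$, $\ell\in\Lambda$, are smooth in $\epsilon$, then $z_\epsilon$ is smooth near $0$.*

*Proof.* By (F), the kernel contains no infinite orthonormal sequence, so it is finite-dimensional. Choose $\ell_1,\dots,\ell_r\in\Lambda$ so that $\tilde\Theta=(\Theta,\ell_1,\dots,\ell_r)$ has injective derivative at $z$.

This derivative is bounded below. Otherwise there would be unit vectors $x_i$ with $\tilde\Theta'(z)x_i\to0$. Injectivity would force $x_i\rightharpoonup0$, contradicting (F).

Thus $\tilde\Theta'(z)$ has a bounded left inverse $L$. By the inverse function theorem, $L\circ\tilde\Theta$ is a local diffeomorphism at $z$. It sends $z_\epsilon$ to a smooth curve. ∎

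**Proof of Theorem A(d).** Suppose that $q_0$ and $q_1=e(q_0,v_0)$ are smooth. Put $\Theta(q,v)=(q,e(q,v))$. Its derivative at $(q_0,v_0)$ has property (F) by Proposition 5.2.

Let $\Lambda$ consist of the functionals
$$\ell(v)=\int_M\langle v,\omega\rangle\,d\hat\mu,\qquad\omega\text{ smooth}. \tag{13}$$
They separate the points of the kernel, whose elements have zero $q$-component.

The curve $z_\epsilon=(\psi_\epsilon^*q_0,\psi_\epsilon^*v_0)$ is continuous. By invariance, $\Theta(z_\epsilon)=(\psi_\epsilon^*q_0,\psi_\epsilon^*q_1)$, which is smooth in $\epsilon$. Each $\ell(\psi_\epsilon^*v_0)$ is also smooth, because a change of variables moves the flow onto the smooth section $\omega$.

By Lemma 5.3, $\psi_\epsilon^*v_0$ is smooth in $\epsilon$ near $0$. By Lemma 5.1, $v_0$ is smooth. Now apply (c). ∎

**Proof of Corollary B.** Take $N=(M,\hat g)$. Immersions $M\to M$ are coverings, and their number of sheets is locally constant. So $\mathcal D$ is a union of components of $Q$. On $\mathcal D$, invariance gives
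$$G_\phi(V\circ\phi,V\circ\phi)=\Phi(\hat g)\|V\|_{k+1,\hat g}^2.$$
This is a constant multiple of the right-invariant metric, so (b) and (d) apply.

For curves, note that the smoothness arguments of this section use only invariance and Lemmas 3.1 and 3.2. These remain true for all $n\ge1$ when $\Phi$ is replaced by $1$. Indeed, Lemma 3.2 needs (11) only with a constant depending on $K$. That version follows from Step 3 of Proposition 2.2 and the ordinary Sobolev inequalities, since $g$ is uniformly equivalent to $\hat g$.

Thus (d) holds for the unweighted metrics. For closed curves and $m=k+1\ge2$, any two $H^m$ immersions in the same component are joined by a minimizing geodesic [Br1]. By (d), it is smooth if its endpoints are. ∎

## 6. The quotient: proof of Theorem A(e)

**Existence of an optimal diffeomorphism.** Let $\phi_i\in\mathcal D$ be a minimizing sequence. Put $\bar g=g(q_1)$ and $g_i=\phi_i^*\bar g$. By Lemma 4.1, the $g_i$ are bounded in $H^k$ and uniformly equivalent to $\hat g$. In particular, the $\phi_i$ are uniformly bi-Lipschitz.

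Fix a smooth embedding $\iota$ of $M$ into a Euclidean space. Put $S_i=d(\iota\circ\phi_i)=\phi_i^*d\iota$. By invariance, $\|S_i\|_{k,g_i}$ and $\sup|S_i|_{g_i}$ do not depend on $i$. Estimate (10), with $u=g_i$, shows that $\iota\circ\phi_i$ is bounded in $H^{k+1}$.

A subsequence therefore converges in $C^1$ to a map $\phi$ of class $H^{k+1}$. This map is bi-Lipschitz, so $\phi\in\mathcal D$. Moreover, $\phi_i^*q_1\to\phi^*q_1$ uniformly, and hence weakly in $H$.

Apply the compactness and semicontinuity argument of §4 to minimizing geodesics from $q_0$ to $\phi_i^*q_1$. The limit path ends at $\phi^*q_1$, so $\phi$ attains the infimum.

It follows that distinct orbits have positive distance. A minimizing geodesic from $q_0$ to $\phi^*q_1$ projects to a shortest path in the quotient. For completeness, take a Cauchy sequence of orbits and pass to a subsequence with summable successive distances. Choosing optimal representatives successively lifts it to a Cauchy sequence in $Q$, which converges.

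**Smoothness.** Let $q_0$ and $q_1$ be smooth. Let $\phi_0$ be optimal, and let $v_0$ be the initial velocity of a minimizing geodesic from $q_0$ to $\phi_0^*q_1$.

Near $\phi_0$, use a standard chart of $\mathcal D$ centred at a nearby smooth diffeomorphism. Its model space $Z$ is a space of $H^{k+1}$ sections. In this chart, the orbit map $\mathcal O(\phi)=\phi^*q_1$ is a nonlinear differential operator with smooth coefficients. It has order one for metrics and order zero for immersions. Hence it is a smooth map into $H$.

At $\phi_0$ it has the following two properties.

(i) *If $\xi_i\rightharpoonup0$ in $Z$, then $\mathcal O''[\xi_i,\xi_i]\rightharpoonup0$ in $H$.* This sequence is bounded in $H$. It tends to zero uniformly because $\xi_i\to0$ in $C^1$.

(ii) *$\mathcal O'$ has property (F).* We have $\mathcal O'(V\circ\phi_0)=\phi_0^*\mathcal L_Vq_1$. Both $V\mapsto V\circ\phi_0$ and $\phi_0^*$ are isomorphisms, and
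$$\|V\|_{H^{k+1}}\le C(\|\mathcal L_Vq_1\|_H+\|V\|_{L^2}).$$
For metrics, this is the elliptic estimate for the Killing operator, whose symbol is injective. For immersions, it follows from the injectivity of $dq_1$.

Define
$$\Theta(q,v,\phi)=\big(q,\ e(q,v)-\mathcal O(\phi),\ \theta(q,v)\circ\mathcal O'(\phi)\big)\in H\times H\times Z^*.$$
Optimality and the first variation formula give $\Theta(q_0,v_0,\phi_0)=(q_0,0,0)$.

We claim that $\Theta'$ has property (F) at this point. The first component controls the variation of $q$. So it suffices to consider $(\eta_i,\xi_i)\rightharpoonup0$ with
$$e_v\eta_i-\mathcal O'\xi_i\to0,\qquad(\theta_v\eta_i)\circ\mathcal O'+\theta\circ\mathcal O''[\xi_i,\cdot]\to0.$$
Evaluate the second relation at $\xi_i$, and use the first relation and (i). This gives
$$\langle\theta_v\eta_i,e_v\eta_i\rangle=-\langle\theta,\mathcal O''[\xi_i,\xi_i]\rangle+o(1)\to0.$$
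By Proposition 5.2, $\eta_i\to0$. Then $\mathcal O'\xi_i\to0$, and (ii) gives $\xi_i\to0$. This proves the claim.

Consider the continuous curve
$$z_\epsilon=(\psi_\epsilon^*q_0,\ \psi_\epsilon^*v_0,\ \phi_0\circ\psi_\epsilon).$$
The isometry $\psi_\epsilon^*$ preserves the orbit of $q_1$ and orthogonality to it. Hence $\Theta(z_\epsilon)=(\psi_\epsilon^*q_0,0,0)$, which is smooth in $\epsilon$.

Let $\Lambda$ consist of the functionals (13) and the functions $\phi\mapsto\int\langle\iota\circ\phi,\omega\rangle\,d\hat\mu$ with $\omega$ smooth. Their differentials separate the points of the kernel. They are smooth along $z_\epsilon$ by a change of variables. Lemma 5.3 shows that $z_\epsilon$ is smooth near $0$. The argument of Lemma 5.1, applied to $\iota\circ\phi_0$, shows that $\phi_0$ is smooth. ∎

## 7. Local metrics: proof of Theorem C

We pinch a neck into two hyperbolic cusps.

The torus $\mathbb T^{n-1}$ embeds as a two-sided hypersurface in $\mathbb R^n$. So $[-2,2]\times\mathbb T^{n-1}$ embeds in a coordinate ball of $M$. Let $g_{\mathbb T}$ be a flat metric on the torus.

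Choose a smooth even function $\rho$ on $\mathbb R$ with $\rho(r)=|r|$ for $|r|\ge1$. Let $\chi_t$ be the flow of $\rho'(r)\partial_r$. For $t\ge0$, it maps $[-2,2]$ onto $[-2-t,2+t]$. On the neck, set
$$g_t=\chi_t^*\tilde g_t,\qquad\tilde g_t=dr^2+e^{2(\rho(r)-t)}g_{\mathbb T}.$$
For $1\le|r|\le2$ we have $g_t=dr^2+e^{2|r|}g_{\mathbb T}$, independently of $t$. We may therefore extend $g_t$ to $M$ by a fixed metric outside the neck.

The volumes $\operatorname{Vol}(g_t)$ stay in a compact subset of $(0,\infty)$. The central torus has distance $t+2$ from the boundary of the neck, so the diameter tends to infinity.

The velocity is $\dot g_t=\chi_t^*\tilde h_t$, where
$$\tilde h_t=2\rho''\,dr^2+2(\rho'^2-1)e^{2(\rho-t)}g_{\mathbb T}.$$
This tensor is supported in $|r|\le1$, a region of $\tilde g_t$-volume $Ce^{-(n-1)t}$. Rescaling local flat coordinates on the torus by $e^{-t}$ identifies each germ of $(\tilde g_t,\tilde h_t)$ with a germ of $(\tilde g_0,\tilde h_0)$ at the same $r$.

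The density $\mathcal Q$ is therefore uniformly bounded on this region, and it vanishes elsewhere. Thus $G_{g_t}(\dot g_t,\dot g_t)\le Ce^{-(n-1)t}$, and the path has finite length. ∎

## 8. Ricci flow: proof of Theorem D

Recall that $\Delta=-\operatorname{tr}\nabla^2$. Perelman's $\lambda(g)$ is the lowest eigenvalue of $4\Delta+\operatorname{Scal}$. Write its positive eigenfunction as $e^{-f/2}$, normalized by $\int e^{-f}d\mu_g=1$. The eigenvalue is simple, so $\lambda$ and $f$ depend smoothly on $g$.

The eigenvalue equation and Perelman's variation formula [Pe, §§1–2] read
$$2\Delta f+|df|^2=\operatorname{Scal}-\lambda, \tag{14}$$
$$d\lambda_g(h)=-\int_M\langle\operatorname{Ric}+\nabla^2f,h\rangle\,e^{-f}d\mu_g. \tag{15}$$

We will write $\operatorname{Ric}+\nabla^2f$ as the image of $\operatorname{Ric}$ under an invertible linear operator that changes each tensor only by a Lie derivative of $g$.

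For $j=1,2$, put
$$L_jy=j\Delta y+\langle df,dy\rangle=j\,e^{f/j}\nabla^*(e^{-f/j}dy).$$
This operator is elliptic and self-adjoint for the measure $e^{-f/j}\mu_g$, and its kernel consists of the constants. It therefore induces a bijection of $C^\infty(M)/\mathbb R$. The inverse is represented by a pseudodifferential operator of order $-2$ that depends smoothly on $g$.

Define two operators of order zero on symmetric $2$-tensors:
$$Sh=h+\nabla^2L_2^{-1}\operatorname{tr}_gh,\qquad\tilde Sh=h-\nabla^2L_1^{-1}\operatorname{tr}_gh .$$
Since $L_2-L_1=\Delta$, we have, modulo constants,
$$\operatorname{tr}_gSh=L_1L_2^{-1}\operatorname{tr}_gh,\qquad\operatorname{tr}_g\tilde Sh=L_2L_1^{-1}\operatorname{tr}_gh .$$
Substitution gives $\tilde SS=S\tilde S=1$. Now set
$$G^{\rm Ric}_g(h_1,h_2)=\int_M\langle Sh_1,Sh_2\rangle_g\,e^{-f}d\mu_g .$$
This is (1) with $P_g=S^*e^{-f}S$. The operator $P_g$ is positive, symmetric, of order zero and smooth in $g$. Its inverse is $\tilde Se^f\tilde S^*$. The construction is natural, so $G^{\rm Ric}$ is invariant.

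Equation (14) says that $L_2f=\operatorname{tr}_g\operatorname{Ric}$ modulo constants. Hence
$$S\operatorname{Ric}=\operatorname{Ric}+\nabla^2f.$$
For every $h$, the difference $Sh-h$ is a Hessian $\nabla^2y=\frac12\mathcal L_{\nabla y}g$. It is annihilated by $d\lambda$, because $\lambda$ is diffeomorphism invariant. By (15),
$$G^{\rm Ric}_g(\operatorname{Ric},h)=-d\lambda_g(Sh)=-d\lambda_g(h).$$
Thus $\operatorname{grad}\lambda=-\operatorname{Ric}$. ∎
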